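\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\res}{\mathsf r}
\DeclareMathOperator{\adj}{adj}

\begin{document}
\title{Singular Euler flows that attain the bounds\\ on the rescaled vorticity moments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kerr's calculations suggested an Euler singularity on which the rescaled vorticity moments $D_m$ are ordered and the $D_m^{-2}$ fall linearly to zero at a common time. A singularity with this scaling is proved to exist. It belongs to a periodic solution of the unforced three-dimensional Euler equations with $C^\infty$ data. For every finite $m$, the product $(T-t)D_m^2$ stays between two positive constants on all of $[0,T)$. With a low enough reference frequency, any prescribed finite number of the moments are ordered throughout. More generally, for each $\beta>0$ there is a smooth solution for which $\int|\omega|^p$ is comparable to $(T-t)^{\beta-p}$ for all finite $p>\beta$. The flows are assembled from Kelvin waves arranged in a tree, whose trunk makes the data smooth and whose branches fix the power laws.
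\end{abstract}

\section{Background}

Two things that one would like to know about a singularity of the Euler equations are how fast its vorticity $\omega$ grows and how much of the fluid takes part. Gibbon's rescaled moments measure both. On $\T^3=(\mathbb R/\mathbb Z)^3$, with a reference frequency $\varpi_0>0$, they are
\begin{equation}\label{eq:Dm}
D_m=(\varpi_0^{-1}\Omega_m)^{\alpha_m},\qquad
\Omega_m=\Big(\int_{\T^3}|\omega|^{2m}\Big)^{1/2m},\qquad \alpha_m=\frac{2m}{4m-3}.
\end{equation}
Smooth Euler flows obey $\dot D_m\le c_m\varpi_0(D_{m+1}/D_m)^{(4m+1)/2}D_m^3$ \cite{Gibbon,Kerr}. If $D_m$ is unbounded as $t\to T$, it follows that
\begin{equation}\label{eq:bound}
D_m^{-2}(t)\le 2c_m\varpi_0\int_t^T(D_{m+1}/D_m)^{(4m+1)/2}\,dt' .
\end{equation}
For ordered moments, $D_{m+1}\le D_m$, the slowest possible blow-up is therefore $D_m^2\sim(T-t)^{-1}$. Kerr \cite{Kerr} observed the ordering for anti-parallel vortices, together with a period in which the higher moments follow this rate. Gibbon \cite{Gibbon} asked whether Euler solutions do track such a singular bound. The ordering was also reported for viscous flows \cite{Donzis}, and the $D_m$ have been evaluated for a formal hairpin model \cite{CG}.

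Singularities are now known to exist. They were first found for $C^{1,\alpha}$ data \cite{Elgindi} and at a wall \cite{ChenHou}. For smooth data with no boundary or force they were obtained on $\mathbb R^3$ \cite{OpenAI,Zheng}, on $\T^3$ \cite{ABC} and with axial symmetry \cite{Axi}. The main theorems of \cite{OpenAI,Zheng,ABC} give $\int_0^T\|\omega\|_\infty dt=\infty$, but they state no rate and make no assertion about finite moments. A self-similar flow with Kerr's rate would have length scale $(T-t)^{1/2}$, an exponent for which there are obstructions under axial symmetry \cite{CIV,Crit}. The flows below are not assumed to be self-similar.

Write $f\asymp g$ if $f/g$ lies between positive constants independent of $t\in[0,1)$.

\begin{theorem}\label{th:main}
For every $\beta>0$ the unforced incompressible Euler equations have a solution $u\in C^\infty([0,1)\times\T^3)$ such that, for every $1\le p<\infty$,
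\[
\int_{\T^3}|\omega|^p\ \asymp\ \int_{\T^3}|\nabla u|^p\ \asymp\
\begin{cases}(1-t)^{\beta-p},&p>\beta,\\ 1+|\log(1-t)|,&p=\beta,\\ 1,&p<\beta.\end{cases}
\]
\end{theorem}

\begin{theorem}\label{th:kerr}
The solution with $\beta=3/2$ has $D_m^{-2}\asymp1-t$ for every finite $m\ge1$, and the two sides of \eqref{eq:bound} are comparable. For each $m_*$ and all sufficiently small $\varpi_0$,
\[
D_1(t)>D_2(t)>\dots>D_{m_*}(t)\qquad\text{for all }0\le t<1 .
\]
\end{theorem}

Several ingredients are borrowed. The waves are those of Craik and Criminale \cite{CC}, and their focusing by a shear is Orr's mechanism \cite{Orr}. Letting each layer amplify the next is the programme of C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}. The instability of a strong rotating shear is used in \cite{OpenAI,ABC}, as is a boundary value problem in time that is controlled by an upper bound on the pressure Hessian. Gevrey norms are used as in \cite{OpenAI}, residuals are passed from step to step as in \cite{ABC}, and means are separated from oscillations as in \cite{Cheverry}.

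In \cite{OpenAI,ABC} the Hessian is bounded above everywhere and in all directions, which is arranged by confining the strong shear to thin layers. Here a bound is needed only within the planes of constant phase of each wave. Each wave can then fill a fixed fraction of the region occupied by its parent.

Section 2 designs the waves along a single trajectory. Section 3 turns them into a smooth Euler flow. Section 4 evaluates its moments, and Section 5 records what is left open.

\section{Initial condition}

The initial velocity is a shear flow carrying infinitely many weak waves. Its design has three elements.
\begin{itemize}
\item Waves come in pairs, called generations. The first wave makes a strong shear. The second is focused by that shear and turns it into an amplifier that acts on a shorter time scale.
\item Each wave is amplified by all of its ancestors.
\item The generations form a tree. The ratio of successive time scales increases along the trunk and returns to a fixed size at the end of every branch.
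\end{itemize}
Below, $C$ denotes absolute constants, $(a\otimes b)y=(b\cdot y)a$ and $\hat a=a/|a|$.

\subsection*{Kelvin waves on one trajectory}

A \emph{path} is a $C^2$ matrix function $F(t)$ with $\det F=1$ for which $H=-\ddot FF^{-1}$ is symmetric. It represents a deformation gradient, with velocity gradient $M=\dot FF^{-1}$ and pressure Hessian $H$. The vorticity of $M$ obeys $\dot\omega=M\omega$. A \emph{covector} is $\xi=F^{-T}n$ with $n\neq0$ constant. A \emph{wave} is a covector together with a solution of
\begin{equation}\label{eq:wave}
\dot v=-Mv+\mu\,\xi/|\xi|^2,\qquad \mu=2\xi\cdot Mv,\qquad v\cdot\xi=0 .
\end{equation}
The vector $z=\int_0^tF^{-1}v$ is perpendicular to $n$. For constant $s$, differentiation shows that $F(I+s\,z\otimes n)$ is a path whose velocity gradient and Hessian are
\begin{equation}\label{eq:add}
M+s\,v\otimes\xi,\qquad H-s\mu\,\hat\xi\otimes\hat\xi .
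\end{equation}
To \emph{add} the wave is to take $s=1$. If $\nu$ is a covector of the old path and $\dot S=-\nu\cdot v$, then $\nu+S\xi$ is a covector of the new one.

The number $\mathcal E=\omega\cdot\xi$ is constant, and the vorticity equation for the new path gives
\begin{equation}\label{eq:B}
\dot B=MB+\mathcal Ev,\qquad B=\xi\times v .
\end{equation}
For two solutions $v,w$ of \eqref{eq:wave} the Wronskian $\det(\xi,v,w)$ is constant. Indeed its derivative is $\det(\omega\times\xi,v,w)$, and these three vectors are perpendicular to $\xi$.

Let $\kappa(t)$ be the positive part of $\max\{Z\cdot HZ:\ Z\perp\xi,\ |Z|=1\}$. The \emph{cost} of $\xi$ on $I\subset[0,1]$ is $\int_I(1-t)\kappa\,dt$. It is unchanged when time is rescaled about $t=1$. Call $v$ \emph{$P$-increasing} if $|v(s)|\le P|v(t)|$ whenever $s\le t$.

\begin{lemma}\label{lem:ode}
On an interval $I\subset[0,1]$ let $|F^{\pm1}|,|M|\le P$, with $P\ge2$, and let $\xi$ have cost at most $1/2$.
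\begin{itemize}
\item[(a)] For bounded $f$, the equation $\dot v+Mv=f$ modulo $\xi$ has a solution $v\perp\xi$, linear in $f$, with $\sup|v|\le P^C\sup|f|$.
\item[(b)] Every wave obeys $|v(t)|\le P^C(|v(s)|+|v(s')|)$ for $s<t<s'$.
\item[(c)] Let $v\ne0$ and $w$ solve \eqref{eq:wave}, with $v$ $P$-increasing after time $s$. Then for some constant $\lambda$ and all $t\ge s$,
\[
|w(t)-\lambda v(t)|\le P^C|w(s)|,\qquad |w(t)|\le P^C|w(s)|\,|v(t)|/|v(s)| .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Take $|n|=1$. (a) If $|I|\le1/P$, solve forwards from zero. Otherwise, for $z\in H^1_0(I;n^\perp)$ put $Z=Fz$ and $v=F\dot z$, so that $\dot v+Mv=\ddot Z+HZ$. Since $|Z(t)|^2\le(1-t)\int_I|\dot Z|^2$,
\[
\int_I\big(|\dot Z|^2-Z\cdot HZ\big)\ge\tfrac12\int_I|\dot Z|^2 .
\]
The Lax--Milgram theorem gives a solution with $\|v\|_{L^2}\le P^C\sup|f|$. The equation then bounds $\dot v$ in $L^2$, and hence $\sup|v|$.

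(b) Take a unit $b\perp\xi(t)$. The function equal to $0$ before $t$ and to $F(\cdot)F(t)^{-1}b$ afterwards solves the forced equation on each side, with $|f|\le P^C$. Subtract the solution given by (a) on $[s,s']$. What remains is a wave on each side, is bounded by $P^C$, and jumps by $b$. Its Wronskian with $v$ gives $|\det(\xi,v,b)(t)|\le P^C(|v(s)|+|v(s')|)$.

(c) Write $w=\phi_1v+\phi_2B$. Then $\phi_2|B|^2$ is the Wronskian and $|\dot\phi_1|\le P^C|\phi_2|$. Let $\lambda$ be the final value of $\phi_1$. As $v$ is $P$-increasing, both $|\phi_1(t)-\lambda|$ and $|\phi_2(t)|$ are at most $P^C|w(s)||v(s)|/|v(t)|^2$. This gives the first bound. At $t=s$ that bound estimates $\lambda$, and the second follows.
\end{proof}

\subsection*{Amplifiers and chains}

Fix an integer $J$, large in terms of $\beta$. Generation $j$ has a real \emph{rank} $r_j\ge J$, where $r_1=J$ and $|r_{j+1}-r_j|\le4$. Put
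\[
R_j=e^{r_j^2},\quad K_j=\exp(r_j^{3/2}),\quad k_j=R_j^{-1/150},\qquad
A_1=1,\quad A_j=R_jA_{j-1},\quad t_j=1-1/A_j .
\]
Working \emph{in units $j$} means using the time $x=A_j(t-1)\in[-1,0]$ on $[t_j,1]$, with $M$ and $H$ divided by $A_j$ and $A_j^2$. A dot is then $d/dx$, $\tau=-x$, and the index $j$ is dropped.

In the rest of this section, $f\lesssim g$ and $f=O(g)$ mean $|f|\le K^Cg$. Note that $K=R^{o(1)}$ as $J\to\infty$. A quantity bounded by $e^{-\sqrt K/C}$ is called \emph{negligible}. It is smaller than any fixed power of $1/R$.

In a right-handed orthonormal frame $e_1,e_2,e_3$, define
\[
c=\frac1{1+x^2},\qquad e_\perp=\sqrt c\,(1,-x,0),\qquad e_\parallel=\sqrt c\,(x,1,0),\qquad
\cM=e_1\otimes e_2+Ke_\parallel\otimes e_\perp .
\]
This model is the shear $e_1\otimes e_2$ with the Orr wave
\begin{equation}\label{eq:orr}
\xi=(1,-x,0),\qquad v=Kc\,(x,1,0),\qquad\mu=2Kc
\end{equation}
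added. Its path is $(I+xe_1\otimes e_2)(I+K\arctan x\;e_2\otimes e_1)=O(1)$. Let $\xi_*$ be the value at $x=-1$ of the model covector that equals $e_3+ke_2$ at $x=0$. Let $\cC_j$ be the cone of vectors within an angle $k^2$ of $\xi_*$. Each generation has its own frame.

Consider the following conditions, in units $j$:
\begin{itemize}
\item[(A)] $|M-\cM|\le k^2$ and $-R\le H\le k$ on $[-1,0]$.
\item[(L1)] $|M-\cM|\le k$ on $[-1,-\frac12]$.
\item[(L2)] $|M|$, $|H|$ and $|F(x)F(x')^{-1}|$ are at most $R^9$ on the interval considered.
\item[(L3)] Each covector that lies in $\cC_{j+1}$ at $t_{j+1}$ lies in $\cC_j$ at $t_j$, and has cost at most $k$ on $[t_j,t_{j+1}]$.
\end{itemize}
Given $d$, put $I_j=[t_j,t_{j+1}]$ for $j<d$, and $I_d=[t_d,1]$. A path on $[0,1]$ is a \emph{chain of length $d$} if it satisfies (A) for $j=d$, and satisfies (L1)--(L3) on each $I_j$, $j<d$, with margin $2^{j-d}R_j^{-100}$. The margin means that these conditions hold for every path whose $M$ and $H$ are that close on $I_j$, in units $j$. Condition (A) implies (L1) and (L2) on $I_d$. Any path close enough to the model is a chain of length one.

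\begin{lemma}\label{lem:grow}
Suppose that (L1) and (L2) hold on each $I_j$, $j\le d$, and that $\xi(t_j)\in\cC_j$, with cost at most $k_j$ on $I_j$. Then there is a wave $(\xi,v)$, $v\neq0$, that is $R_j^C$-increasing on each $I_j$ and is multiplied in size by at least $e^{\sqrt{K_j}/8}$ between $x=-\frac34$ and $x=-\frac12$. On that interval it satisfies \eqref{eq:cone} below.
\end{lemma}

\begin{proof}
Start at $x=-1$ in units $j$. As long as $|M-\cM|\le k$, a suitable multiple of $\xi$ has $\xi-e_3=O(k)$ and $\dot\xi=O(k)$. Since $\dot e_\perp=-ce_\parallel$ and $\dot e_\parallel=ce_\perp$, equation \eqref{eq:wave} gives
\[
\dot v_\perp=xcv_\perp-2cv_\parallel+O(k|v|),\qquad
\dot v_\parallel=-(K-1)v_\perp-xcv_\parallel+O(k|v|).
\]
While $|\gamma|\le1$, the slope $\gamma=-v_\perp/v_\parallel$ therefore obeys
\begin{equation}\label{eq:ric}
\dot\gamma=2c-(K-1)\gamma^2+2xc\gamma+O(k).
\end{equation}
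So the condition
\begin{equation}\label{eq:cone}
\gamma>0,\qquad K\gamma^2/c\in[\tfrac32,3]
\end{equation}
is preserved forwards in time, and the same is true with the narrower interval $[1.9,2.1]$. Under \eqref{eq:cone}, $|v_\parallel|$ grows at a rate at least $0.8\sqrt K$.

Choose $v(0)$ satisfying \eqref{eq:cone}. Suppose that \eqref{eq:cone} holds at the time $s$ with $x=-\frac34$ in units $j$. The stated gain follows. Apply Lemma \ref{lem:ode}(b) on $I_j\cup I_{j+1}$, or on $I_d$ alone if $j=d$. In units $j$ and with labels taken at $t_j$, one can use $P=R_j^C$. With the middle time at $x=-\frac12$, the lemma shows that $|v|$ never falls back below $|v(s)|$. Applied again with an arbitrary middle time, it shows that $v$ is $R_j^C$-increasing from $s$ to the end of this interval.

Now pass to units $j+1$, and compare $v$ with a solution that starts at $x=-1$ with $\gamma=\sqrt{2c/K}$. That solution stays in the narrower interval and gains $e^{\sqrt K/8}$ by $x=-\frac34$, while $v$ loses at most $R^C$. By the Wronskian, the angle between their lines is then negligible. Hence \eqref{eq:cone} holds for $v$ at $x=-\frac34$, which closes the induction.
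\end{proof}

\subsection*{One more generation}

\begin{lemma}\label{lem:gen}
Let $F$ be a chain of length $d$ and let $r_{d+1}$ be given. One can add a wave to $F$, giving $F'$, and a wave to $F'$, giving $F''$, so that the following hold.
\begin{itemize}
\item[(a)] Both waves satisfy the hypotheses and conclusions of Lemma \ref{lem:grow}.
\item[(b)] For each, $|v||\xi|\le A_dR_d^2$ on $I_d$, and $|v||\xi|\le2^{j-d}A_j$ on $I_j$ for $j<d$.
\item[(c)] Every path whose $M$ and $H$ are within $2^{-d-2}\min_{j\le d}R_j^{-100}$ of those of $F''$ is a chain of length $d+1$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider any wave from Lemma \ref{lem:grow} with $|v||\xi|\le A_dR_d^2$ on $I_d$. The gains outweigh the powers of $R$ allowed by (L2). So on $I_j$, $j<d$, the wave changes $M$ and $H$ in units $j$ by at most
\[
\prod_{j<j'\le d}e^{-\sqrt{K_{j'}}/9},
\]
which is less than an eighth of the margin. This disposes of the earlier intervals.

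From now on use units $d$. Write $K=K_d$, $k=k_d$, $K'=K_{d+1}$ and $k'=k_{d+1}$. Within this proof let $R$ stand for $R_{d+1}=R_d^{1+o(1)}$, and put
\[
\eps=k'^3=R^{-1/50},\qquad Y=\eps^{-5}=R^{1/10},\qquad\tau_1=Y/R .
\]

\emph{Step 1: the first wave.} Let $\xi(-1)$ be the positive multiple of $\xi_*$ for which $|\xi(0)|=1$. By (A) and (L3), Lemma \ref{lem:grow} applies. Normalise its wave by $|v(0)|=R$ and $v_\parallel(0)>0$. By (A), condition \eqref{eq:cone} holds on all of $[-\frac34,0]$, and $v$ is negligible on $[-1,-\frac12]$. Also $\mathcal E=K-1+O(k)$ and $|\mu|\lesssim R$. The frame of generation $d+1$ is
\[
f_1=\hat v(0),\qquad f_2=\xi(0),\qquad f_3=f_1\times f_2=-\hat B(0).
\]

Let $\nu_1,\nu_2$ be the covectors of $F$ that equal $f_1$ and $-f_3$ at $x=0$. We claim that
\begin{equation}\label{eq:signs}
-\nu_1\cdot B\gtrsim\tau|v|,\qquad\nu_2\cdot v\ge0\qquad\text{for }0\le\tau\le\tfrac34 .
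\end{equation}
For either covector, $\nu_\parallel=\sqrt c\,\nu_\parallel(0)+O(k)$. This is positive for $\nu_1$ and negative for $\nu_2$, and $|\nu_\parallel|\gtrsim1$. The slope $s=\nu_\perp/\nu_\parallel$ starts above $-1$ and obeys
\[
ds/d\tau=K+(1-x^2)c+2\tau cs+O(k)\ge K-2 .
\]
By \eqref{eq:ric} and \eqref{eq:cone}, $|d\gamma/d\tau|\le2$ and $d(1/\gamma)/d\tau\le K/2$. Moreover
\[
\frac{-\nu_1\cdot B}{\nu_{1\parallel}v_\parallel}=s+\gamma+O(k),\qquad
\frac{\nu_2\cdot v}{\nu_{2\parallel}v_\perp}=s-\frac1\gamma+O(k).
\]
Each error term contains a factor $\xi-e_3$, so its derivative is also $O(k)$. Both left sides vanish exactly at $\tau=0$, and both denominators are positive. The two ratios are thus at least $K\tau/3$, which proves \eqref{eq:signs}.

\emph{Step 2: the second covector.} Define
\[
\nu=\nu_1+\eps\nu_2,\qquad S(x)=\int_x^0\nu\cdot v,\qquad\zeta=\nu+S\xi .
\]
By \eqref{eq:B} and \eqref{eq:signs}, for $\tau\le\frac34$,
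\begin{equation}\label{eq:parts}
\int_x^0\nu_1\cdot v=\frac{-\nu_1\cdot B}{\mathcal E}\gtrsim\tau|v|,\qquad
\int_x^0\nu_2\cdot v=\frac{R-\nu_2\cdot B}{\mathcal E}\ge0 .
\end{equation}
At each time either $|\nu_2\cdot B|\le R/2$ or $|v|\gtrsim R$. Hence
\begin{equation}\label{eq:S}
\eps R\tau\lesssim S\lesssim R\tau,\qquad|v|/S\lesssim1/\tau .
\end{equation}
For $\tau_1\le\tau\le1$, the covector $\zeta$ of $F'$ is therefore within an angle $O(1/(\eps R\tau))$ of $\xi$. In particular $\zeta(-1)\in\cC_d$. By \eqref{eq:add}, its cost on $I_d$ is at most
\[
\frac k2+O\Big(R\tau_1^2+\int_{\tau_1}^1\frac{R\,\tau\,d\tau}{(\eps R\tau)^2}\Big)=\frac k2+O(Y^2/R).
\]
With labels taken at $x=-1$ one has $|F'^{\pm1}|\lesssim R$. So Lemma \ref{lem:grow} applies to $F'$ and gives a wave $(\zeta,w)$.

\emph{Step 3: the second amplitude.} Let $w^\circ$ be the amplitude on $(F',\zeta)$ such that
\[
U=Sw^\circ=\phi_1v+\phi_2B+\phi_3\xi
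\]
has $(\phi_1,\phi_2)=(1,0)$ at $\tau=\frac34$. Consider first $\tau_1\le\tau\le\frac34$. The constraint gives $\xi\cdot U=-\nu\cdot U/S$, so that $\phi_3=O(|U|/S)$. Equation \eqref{eq:wave} becomes
\[
\dot U+MU=\frac{(\nu\cdot U)v-(\nu\cdot v)U}{S}+O\Big(\frac{|U|}S+\frac{|v||U|}{S^3}\Big)\zeta .
\]
Take the components along $B$ and $v$, using \eqref{eq:B} and \eqref{eq:S}. As long as $|\phi_1|+|\phi_2|\le2$,
\[
\frac d{dx}\frac{\phi_2|B|^2}{S}=O\Big(\varrho\,\frac{|B|^2}{S}\Big),\qquad
\dot\phi_1=O\Big(\frac{|\phi_2|}\tau+\varrho\Big),\qquad
\varrho=\frac1S+\frac{|v|}{S^2}\lesssim\frac1{\eps R\tau^2}.
\]
Since $B$ is $2$-increasing, the first equation gives $\phi_2=O(1/(\eps^2R\tau))$. The second gives the same bound for $\phi_1-1$. Both are $O(\eps^3)$, so the proviso holds throughout, and
\begin{equation}\label{eq:far}
|Sw^\circ-v|\lesssim\frac{|v|}{\eps^2R\tau}\qquad\text{for }\tau_1\le\tau\le\tfrac34 .
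\end{equation}

For $\tau\le\tau_1$ use $y=Rx\in[-Y,0]$, $W=w^\circ/R$ and the frame $f_1,f_2,f_3$. There $M'/R=f_1\otimes f_2+O(Y/R)$ and $\zeta=(1,-y,-\eps)+O(Y^2/R)$. Up to coefficients of size $O(Y^2/R)$,
\[
\frac{dW}{dy}=-W_2f_1+\frac{2W_2}{1+\eps^2+y^2}\,(1,-y,-\eps).
\]
This system conserves $(1+\eps^2+y^2)W_2$, and its forward propagator is at most $CY^2$. The omitted coefficients thus change a bounded solution by $O(Y^5/R)=O(Y^{-5})$. At $y=-Y$, \eqref{eq:far} gives $W=(f_1+O(\eps^3))/Y$, and the constraint then gives $W_2=-(1+O(\eps^3))/Y^2$. Consequently
\begin{equation}\label{eq:near}
W_2=-\frac{1+O(\eps^2)}{1+y^2},\qquad
|W_3|\lesssim\frac{\eps^3}{Y}+\frac{\eps}{1+y^2},\qquad
W_1=yW_2+\eps W_3+O(Y^2/R).
\end{equation}

In particular $w^\circ$ is $R^C$-increasing. The wave $w$ gains $e^{\sqrt K/8}$ on $[-\frac34,-\frac12]$. By Lemma \ref{lem:ode}(c) it can therefore be normalised so that $w+K'w^\circ$ is negligible on $[-\frac34,0]$. It is then negligible on $[-1,-\frac12]$. Add it to obtain $F''$.

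Now $|w||\zeta|\lesssim R$, which completes (a) and (b). With labels at $x=-1$ one has $|F''^{\pm1}|\lesssim R^4$. By \eqref{eq:S}, \eqref{eq:far} and \eqref{eq:near}, the coefficient $\mu'=2\zeta\cdot M'w$ satisfies
\begin{equation}\label{eq:mu}
0<\mu'\lesssim R^2\quad(\tau\le\tau_1),\qquad|\mu'|\lesssim R+\tau^{-2}\quad(\tau\ge\tau_1).
\end{equation}
So (L1) and (L2) hold for $F''$ on $I_d$. For $y\in[-1,0]$, \eqref{eq:near} shows that $M''/R$ is within $O(\eps)$ of the model with parameter $K'$. There $H''/R^2$ is $O(1)$ and is bounded above by $O(1/R)$. This is (A) for generation $d+1$, with room to spare.

\emph{Step 4: condition (L3).} Let $\sigma$ be a covector of $F''$ that lies in $\cC_{d+1}$ at $y=-1$. Normalise it so that its components at $x=0$, in the new frame, are $(\sigma_1,\sigma_2,\sigma_3)=(0,k',1)+O(k'^2)$. Let $\nu'$ be the covector of $F$ with this final value. Then
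\[
\sigma=\nu'+S_1\xi+S_2\zeta,\qquad S_1=\int_x^0\nu'\cdot v,\qquad S_2=\int_x^0(\nu'+S_1\xi)\cdot w .
\]
Since $\nu'=\sigma_1\nu_1+\sigma_2\xi-\sigma_3\nu_2$, \eqref{eq:parts} gives $-2/\eps\le S_1/S\le|\sigma_1|$.

For $\tau\le\tau_1$ one has $\nu'+S_1\xi=\sigma(0)-y\sigma_1f_2+O(Y^2/R)$. By \eqref{eq:near}, at $\tau=\tau_1$,
\[
S_2=K'\big(\tfrac\pi2k'+O(k'^2)\big),\qquad S_1/S=O(k'^2).
\]
For $\tau_1\le\tau\le\frac34$, the relation $\zeta\cdot w^\circ=0$ and \eqref{eq:far} give
\[
(\nu'+S_1\xi)\cdot w^\circ=\Big(\nu'-\frac{S_1}S\nu\Big)\cdot w^\circ
=-\frac d{dx}\frac{S_1}S+O\Big(\frac1{\eps^3R\tau^2}\Big).
\]
On this range it follows that $S_2=K'(\frac\pi2k'-S_1/S+O(k'^2))$. Therefore
\[
\sigma=(\nu'+S_2\nu)+(S_1+S_2S)\xi,\qquad|\nu'+S_2\nu|\lesssim1/\eps,\qquad S_1+S_2S\ge k'S .
\]
So $\sigma$ is within an angle $O(1/(\eps^3R\tau))$ of both $\xi$ and $\zeta$. This persists back to $\tau=1$, because the new waves are negligible there. Hence $\sigma(-1)$ is within an angle $k^2/2$ of $\xi_*$. By \eqref{eq:add} and \eqref{eq:mu}, its cost is at most
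\[
\frac k2+O\Big(R\tau_1^2+\int_{\tau_1}^1\frac{(R+\tau^{-2})\,\tau\,d\tau}{(\eps^3R\tau)^2}\Big)
=\frac k2+O(\eps^4)\le\frac{3k}4 .
\]

By (L2), a change of $R_d^{-100}$ in $M$ and $H$ alters the propagators, the directions of covectors and their costs by less than $R_d^{-50}$. So (L1)--(L3) hold on $[t_d,t_{d+1}]$ with margin $R_d^{-100}$. On every interval, the two waves and the perturbation in (c) leave at least half of the margin. This proves (c).
\end{proof}

\subsection*{The tree}

The \emph{trunk} has ranks $J,J+1,J+2,\dots$. A \emph{branch} leaves it after an integer rank $s\ge2J$ and continues with the ranks $s+\lambda,\ s-1+\lambda,\ \dots,\ J+\lambda$, where $\lambda\in[0,4]$. Its last generation has $\log A$ equal to
\[
E(s,\lambda)=\sum_{q=J+1}^sq^2+\sum_{q=J}^s(q+\lambda)^2 .
\]
Now $E(s,4)-E(s,0)\ge3s^2>2(s+1)^2=E(s+1,0)-E(s,0)$. So each integer $b\ge E(2J,0)$ can be assigned one branch that ends at $A=e^b$, with at most $3s^2$ branches leaving at rank $s$. Along any line of descent $\sum k_j\le1/2$.

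Give each generation a target volume
\begin{equation}\label{eq:V}
V=A^{-3\beta/2}\ \text{ on the trunk},\qquad V=200^qe^{-\beta b}\ \text{ on branch }b,
\end{equation}
where $q$ is the number of generations still to come on the branch. The children of any generation have total target volume at most $V/200$. This is clear on a branch. At a branching point $\log A\ge s^3/4$ and $e^b\ge A^2$, so the ratio is at most $e^{-3\beta s^2/2}+3s^2200^se^{-\beta s^3/8}$. Elsewhere on the trunk only the first term is present. Both are small for large $J$.

\section{From Kelvin waves to an Euler flow}

We construct maps $X_l(t,a)$, $0\le t\le1$, with $X_l-a$ periodic, that solve the Lagrangian equations
\[
F^T\ddot X=\text{a gradient},\qquad\det F=1,\qquad F=\nabla X,
\]
with increasing accuracy. Let $\psi$ be odd, $1$-periodic and of Gevrey class $2$, with $\psi(\theta)=\theta$ for $|\theta|\le\frac18$. Begin at level $l_0=2J+1$ with the exact solution $X_{l_0}=a+t\psi(a_2)e_1$. The wave \eqref{eq:orr} is inserted at level $l_0+1$. The waves of all generations at depth $j\ge2$ in the tree are inserted at levels $2J+2j-1$ and $2J+2j$.

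The ranks at level $l$ are at most $l$. Let $P_l$ denote any quantity $\exp(Cl^3)$, and let $O(\cdot)$ have its usual meaning. Put
\[
\ell_l=e^{-l^4},\qquad N_l=e^{\Lambda\,l!}=N_{l-1}^{\,l},\qquad i=i(l)=\max(l_0,\lfloor l^{1/4}\rfloor).
\]
Fix $\Lambda$, after $J$, so large that for all $l>l_0$
\begin{equation}\label{eq:par}
e^{l^6}\le N_i,\qquad10\log N_{l+1}\le N_i,\qquad\exp(P_i)\le N_{l-1}.
\end{equation}
This is possible because $l^6\le(i+1)^{24}$, and because either $i=l_0$ or $P_i\le\exp(Cl^{3/4})$.

\subsection*{Phases, norms and residuals}

Level $l$ introduces a phase $\theta_l\in\T$ and finitely many disjoint closed cubes in the torus of the earlier variables. Each cube carries a constant unit vector $n$ and lies over the interior of a cube of the preceding level, if there is one. Let $\cA_l$ consist of the spatially smooth functions of $a$ and the phases up to $\theta_l$ that do not depend on $\theta_{l'}$ away from the cubes of level $l'$, for each $l'\le l$. On $\cA_l$ the components of
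\[
\nabla_l=\nabla_{l-1}+N_l\,n\,\partial_{\theta_l},\qquad\nabla_{l_0}=\nabla_a,
\]
are commuting derivations. A function in $\cA_l$ is the sum of its mean over $\theta_l$, written $\bar f\in\cA_{l-1}$, and an oscillation $f^*$ supported over the cubes.

To \emph{freeze} $\theta_l$ is to substitute $\theta_l=N_l\,n\cdot a$ over each cube. Freezing the phases in order gives smooth functions of $a$, and turns $\nabla_l$ into $\nabla_a$. The \emph{volume} of a set means the Lebesgue measure of the labels $a$ that fall in it when all phases are frozen. While level $l$ is built, the phases up to $\theta_{i(l)}$ are frozen in all earlier functions and sets, and the others remain independent variables.

For a positive weight $g(t)$, which may differ from cube to cube, use the norms
\[
\|f\|_{\rho,g}=\sum_{q\ge0}\frac{\rho^q}{(q!)^2}\max_{|\alpha|=q}\ \sup\frac{|\partial^\alpha f|}{g}.
\]
Here $\partial^\alpha$ acts on $a$ and the unfrozen phases. The size $|\cdot|$ includes two time derivatives, as $|f|+|\dot f|+\frac12|\ddot f|$, except for momentum residuals, where it includes none. An omitted weight is $1$.

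By the Leibniz rule these norms are submultiplicative, with the weights multiplying. Freezing $\theta_i$ does not increase a norm if $\rho$ is divided by $2N_i$. For $\rho'<\rho$,
\begin{equation}\label{eq:loss}
\|\partial f\|_{\rho',g}\le C\rho\,(\rho-\rho')^{-2}\|f\|_{\rho,g}.
\end{equation}

Let $\rho_{l_0}\le1$ be a radius at which $\psi$ and $\psi'$ have finite norm. At level $l$ put $\rho=\rho_{l-1}$, divided by $2N_i$ if a new phase has just been frozen, and set $\rho_l=\ell_l^4\rho$. All earlier bounds hold at radius $\rho$, and $\rho_l\ge N_i^{-3}$ by \eqref{eq:par}. The work at level $l$ uses radii that decrease from $2\rho_l$ to $\rho_l$ in at most $10N_i$ steps of size $\rho_l/(10N_i)$. By \eqref{eq:loss}, a derivative then costs one step and a factor $N_i^6$. These radii are omitted from the notation.

A pair $\res=(f,e)$ is a \emph{residual} of $X$ if
\[
F^T\ddot X=f+\nabla_l\pi,\qquad\det F=1+\nabla_l\cdot e,\qquad F=\nabla_lX .
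\]
Two pairs are \emph{equivalent} if they differ by a gradient in the first entry and a divergence-free field in the second. By the product rule and Piola's identity, $X+Z$ has the residual $\res+\cL_FZ+\mathcal Q_F(Z)$, where
\begin{gather*}
\cL_FZ=\big(F^T\ddot Z-\ddot F^TZ,\ (\adj F)Z\big),\\
\mathcal Q_F(Z)=\Big((\nabla_lZ)^T\ddot Z,\ \int_0^1[\adj(F+s\nabla_lZ)-\adj F]Z\,ds\Big).
\end{gather*}

Call a pair \emph{trivial} at level $l$ if it is supported over the cubes, with $f\parallel n$ and $e\perp n$. Suppose that a trivial pair has zero mean, and let $\partial^{-1}$ be the zero-mean primitive in $\theta_l$. Subtracting
\[
N_l^{-1}\big(\nabla_l\,\partial^{-1}(n\cdot f),\ \nabla_l\times\partial^{-1}(e\times n)\big)
\]
cancels the pair, apart from the terms that contain $\nabla_{l-1}$. Thus
\begin{equation}\label{eq:triv}
\text{a trivial pair of zero mean is equivalent to one smaller by a factor }N_{l-1}^8/N_l .
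\end{equation}
The same holds at every unfrozen earlier level.

We shall obtain, with $F_l=\nabla_lX_l$ and at radius $\rho_l$,
\begin{equation}\label{eq:ind}
\|F_l\|\le P_l,\qquad\|F_l-F_l^\sharp\|\le N_l^{-1/2},\qquad\|\res_l\|\le N_{l+1}^{-2}.
\end{equation}
Here $\res_l$ is a residual of $X_l$, and $F^\sharp_l$ is defined in \eqref{eq:eta} for $l>l_0$. Assume these bounds at the earlier levels.

\subsection*{Cubes and their waves}

Each level has a \emph{good set} $G_l$, starting from $G_{l_0}=\{|a_2|\le\frac1{16}\}$. At level $l$, divide the torus of the earlier variables, whose dimension is less than $l$, into cells of side $\delta\in[\ell_l\rho/2,\ell_l\rho]$. By averaging over translations of the grid, arrange that the points within $4\ell_l\delta$ of cell boundaries have volume at most $8l\ell_l$.

Only cells that meet $G_{l-1}$ are used. For the second wave of a generation, and for \eqref{eq:orr}, all such cells are used. For first waves, the cells that meet a parent's good set are shared among its children, each receiving a volume between $V$ and $2V$. That there are enough cells is checked below.

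The cubes are the chosen cells shrunk by $\ell_l\delta$ on every side. Let $\chi$ be a product of Gevrey cutoffs on each cube, equal to $1$ on the cell shrunk by $2\ell_l\delta$. It has norm at most $2$ at radius $2\rho_l$. Let $G_l$ consist of the cells shrunk by $3\ell_l\delta$, times $\{|\theta_l|\le\frac1{16}\}$. The cells of level $l+1$ are so small that any which meets $G_l$ lies in the \emph{plateau} $\{\chi=1,\ |\theta_l|\le\frac18\}$. If a phase has been frozen in between, the factor $2N_i$ in the radius accounts for it.

To estimate the volume of $G_l$, take a cutoff that passes from $0$ to $1$ between the cells shrunk by $3\ell_l\delta$ and by $4\ell_l\delta$. As a function of $a$, its gradient is at most $N_{l-1}^C$. Integrate it against the indicator of $|\theta_l|\le\frac1{16}$, and integrate by parts along $n$. This shows that cells of total volume $V'$ produce good volume at least $V'/8-O(l\ell_l)$.

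At level $l$ each target satisfies $V\ge e^{-C\beta l^3}\gg l\ell_l$, and each cell has volume at most $\ell_l$. Hence
\begin{equation}\label{eq:vol}
\text{each completed generation has good volume at least }V/100 .
\end{equation}
This includes the first generation, where $V=1$. By the last paragraph of Section 2, it leaves enough cells for the children.

Each cube receives a reference path $F_c$ and a wave on it, with
\begin{equation}\label{eq:ref}
\|F_{l-1}-F_c\|\le P_l\ell_{l-1}\quad\text{on the cube}.
\end{equation}
The variation of $F_{l-1}$ over a cube is at most $P_l\ell_l$ in this norm, so it is enough to check \eqref{eq:ref} at one point. At level $l_0+1$ take the exact shear and \eqref{eq:orr}. For a second wave take the path $F'$ and the second wave of Lemma \ref{lem:gen} that belong to the enclosing cube.

For a first wave, evaluate $F_{l-1}$ at a good point of the cell and correct it to a path, as follows. Both $\det F_{l-1}-1$ and $F_{l-1}^T\ddot F_{l-1}-\ddot F_{l-1}^TF_{l-1}$ are derivatives of $\res_{l-1}$, and so are $O(N_l^{-1})$. Put
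\[
\tilde F=(\det F_{l-1})^{-1/3}F_{l-1},\qquad\Gamma=\tilde F^T\dot{\tilde F}-\dot{\tilde F}^T\tilde F .
\]
Let $\Theta$ be the rotation with $\Theta(0)=I$ and $\Theta^T\dot\Theta=-\frac12\tilde F^{-T}(\Gamma-\Gamma(0))\tilde F^{-1}$. Then $F_c=\Theta\tilde F$ is a path, within $P_l/N_l$ of $F_{l-1}$ in $C^2$. By \eqref{eq:step} at the preceding level and Lemma \ref{lem:gen}(c), it is a chain. Apply Lemma \ref{lem:gen} to it with the rank prescribed by the tree.

In each case normalise the wave so that $\xi=F_c^{-T}n$ with $|n|=1$. This defines $n$. Since $z(0)=0$ at every level, $F_c(0)$ stays close to $I$. By (L2) and Lemma \ref{lem:grow}, the path, its inverse and its derivatives are bounded by $P_l$, the total cost of $\xi$ is at most $1/2$, and $v$ is $P_l$-increasing. Condition (L2) also gives
\begin{equation}\label{eq:crude}
|M_c(t)|\le R_1^9(1-t)^{-10}.
\end{equation}

Two weights are needed. On each cube of level $l$ put
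\[
g(t)=\max_{[0,t]}|v|\Big/\max_{[0,1]}|v|.
\]
Next take a bound $P_*=P_i\ge R_1^9$ for $|\dot F_iF_i^{-1}|$, and put
\[
t_*=1-1/P_*,\qquad h(t)=\exp\big(P_*^{11}(t_*-t)_+\big).
\]
By \eqref{eq:par}, $g\le1\le h\le N_{l-1}$.

\begin{lemma}\label{lem:trans}
On the cubes of level $l'$, the equation $\cL_{F_{l'-1}}Z=\res$ modulo trivial pairs has a linear solution operator that acts pointwise in space. Its norm is at most $P_{l'}$, with weight $g$ if $l'=l$ and with weight $h$ if $i<l'<l$.
\end{lemma}

\begin{proof}
Replace $F_{l'-1}$ by $F_c$, and write $Z=F_c((n\cdot e)n+z)$ with $z\perp n$. The equation for $F_c\dot z$ is the forced equation of Lemma \ref{lem:ode}(a).

For the weight $g$, solve forwards from zero and take $z(0)=0$. By Lemma \ref{lem:ode}(c) the propagator from $s$ to $t$ is at most $P_l\,g(t)/g(s)$.

For the weight $h$, use Lemma \ref{lem:ode}(a) on $[t_*,1]$, continue backwards, and take $z(1)=0$. Before $t_*$ an unforced amplitude changes at a rate at most $|M_c|\le P_*^{11}$, by \eqref{eq:crude}, and $h$ absorbs this.

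These operators act only in time, so they commute with spatial derivatives. By \eqref{eq:ref}, a Neumann series replaces $F_c$ by $F_{l'-1}$.
\end{proof}

The operator preserves zero means, and it preserves vanishing to infinite order at cube boundaries. It therefore maps oscillations in $\cA_{l'}$ to oscillations in $\cA_{l'}$.

The displacement $F_cz$ of the reference wave makes $\cL_{F_c}(F_cz)$ trivial. Correct it by Lemma \ref{lem:trans} and multiply by $\chi$. This gives $\eta\in\cA_{l-1}$ for which $\cL_{F_{l-1}}\eta$ is trivial. It satisfies the following bounds and defines $F_l^\sharp$:
\begin{equation}\label{eq:eta}
\|\eta\|_g\le P_l,\qquad\|\eta-\chi F_cz\|_g\le P_l\ell_{l-1},\qquad
F_l^\sharp=F_{l-1}+\psi'(\theta_l)\,\eta\otimes n .
\end{equation}
Abbreviate $F=F_{l-1}$. Since $F^{-1}\eta\perp n$,
\begin{equation}\label{eq:diff}
\cL_{F_l^\sharp}Z-\cL_FZ=\psi'(\theta_l)\big((\eta\cdot\ddot Z-\ddot\eta\cdot Z)\,n,\ -(n\cdot(\adj F)Z)\,F^{-1}\eta\big).
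\end{equation}
This pair is trivial for every $Z$. It is the reason why the Hessian need not be bounded in the direction of $\xi$.

\subsection*{Removing the residual}

On $\cA_l$ put $\|f\|_*=\|\bar f\|_h+\|f^*\|_g$. Then $\|f\|\le N_{l-1}\|f\|_*$ and $\|ff'\|_*\le CN_{l-1}\|f\|_*\|f'\|_*$.

\begin{lemma}\label{lem:inv}
For each pair $\res$ in $\cA_l$ there is $Z\in\cA_l$, with $\|Z\|_*\le N_i^{13}\|\res\|_*$, such that $\cL_{F_l^\sharp}Z-\res$ is equivalent to a pair of norm at most $\frac14\|\res\|_*$. Three steps of radius are used.
\end{lemma}

\begin{proof}
Descend through the levels $l'=l,l-1,\dots,i+1$. At level $l'$, apply Lemma \ref{lem:trans} to the oscillation $\res^*$ of the current source, obtaining $Z^*$. By \eqref{eq:diff}, the pair $\mathsf t=\cL_{F^\sharp_{l'}}Z^*-\res^*$ is trivial. Pass $\bar\res-\bar{\mathsf t}$ down to level $l'-1$. Its norm with weight $h$ is at most $P_{l'}$ times that of the source.

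Suppose that the lower levels return $\bar Z$, and put $Z=Z^*+\bar Z$. Apart from their own error, $\cL_{F^\sharp_{l'}}Z-\res$ consists of $\mathsf t^*$ and the expression \eqref{eq:diff} for $\bar Z$. Both are trivial with zero mean, so \eqref{eq:triv} applies. If $l'=l$, changing the weight $gh$ to $g$ loses a further factor $N_{l-1}$. If $l'<l$, then $F^\sharp_{l'}$ must also be replaced by $F_{l'}$, using \eqref{eq:ind}. In every case the new error carries a factor $N_{l'}^{-1/2}$.

At level $i$ all functions depend on $(t,a)$ alone. Write $F=F_i$ and $Lz=F^TF\ddot z+2F^T\dot F\dot z$. Take $Z=F(e+z)$, where $z$ is divergence-free and
\[
\mathbb PLz=\mathbb P(f-Le),\qquad z(1)=\dot z(1)=0 .
\]
Here $\mathbb P$ is the Leray projection, constants being retained. Since $F^TF$ is positive definite, this is a linear ordinary differential equation in $L^2$. Pairing it with $\dot z$ gives
\[
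\Big|\frac d{dt}\|F\dot z\|_{L^2}\Big|\le P_*\|F\dot z\|_{L^2}+P_i\|f-Le\|_{L^2}.
\]
For $s\ge t$ one has $e^{P_*(s-t)}\le3h(t)/h(s)$. So the solution operator has norm $P_i$ in $L^2$ with weight $h$.

Differentiate the equation in $a$, which commutes with $\mathbb P$, and sum with the factors $\rho^q/(q!)^2$ at the working radius. Terms with a differentiated coefficient carry a factor $P_i\ell_l$ and are absorbed. Two more derivatives convert $L^2$ bounds into uniform bounds, so $\|Z\|_h\le P_iN_i^{12}\|\res\|_h$. The error at this level is
\[
\big((F^T\ddot F-\ddot F^TF)(e+z),\ (\det F-1)(e+z)\big).
\]
Its coefficients are derivatives of $\res_i$, and so are smaller than $N_{i+1}^{-1}$.

By \eqref{eq:par}, the product of all the $P_{l'}$ is at most $N_i^{1/2}$. This gives the bound on $Z$, and a total relative error of at most $N_i^{14}\sum_{l'>i}N_{l'}^{-1/2}\le\frac14$.
\end{proof}

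To build $X_l$, first add $Z=N_l^{-1}\psi(\theta_l)\eta$ to $X_{l-1}$. The terms of order $N_l^{-1}$ in the residual are
\[
N_l^{-1}\psi\,\cL_{F_{l-1}}\eta+N_l^{-1}\psi\psi'\,\big((\eta\cdot\ddot\eta)n,\ 0\big).
\]
The second entry of $\mathcal Q$ makes no contribution at this order, because $n\cdot(\adj F_{l-1})\eta=0$. The displayed pair is trivial with zero mean. Using \eqref{eq:triv} and \eqref{eq:ind}, we obtain a residual with $\|\res\|_*\le N_{l-1}^CN_l^{-2}$.

Now repeatedly subtract the field $Z$ of Lemma \ref{lem:inv}. As long as the residual halves at each pass, the corrections sum to at most $N_{l-1}^CN_l^{-2}$, and the current gradient $F$ has $\|F-F^\sharp_l\|_*\le N_{l-1}^C/N_l$. The terms $(\cL_F-\cL_{F_l^\sharp})Z$ and $\mathcal Q_F(-Z)$ then total at most
\[
N_{l-1}^CN_l^{-1}\|\res\|_*\le\tfrac14\|\res\|_* ,
\]
since $N_l=N_{l-1}^{\,l}$. So the residual does halve at each pass. After $\lceil4\log N_{l+1}\rceil\le N_i$ passes, each using four steps of radius, \eqref{eq:ind} holds. The constant in its first bound does not deteriorate, since $F_l$ is a sum of increments each bounded through its own reference path.

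By \eqref{eq:add}, \eqref{eq:ref} and \eqref{eq:eta}, with $M_l=\dot F_lF_l^{-1}$,
\begin{equation}\label{eq:step}
F_l=F_c(I+\chi\psi'\,z\otimes n)+O(P_l\ell_{l-1}),\qquad
M_l=M_{l-1}+\chi\psi'\,v\otimes\xi+O(P_l\ell_{l-1}).
\end{equation}
The first relation holds over the cubes, with two time derivatives, and the second holds everywhere. On the plateau $\chi\psi'=1$. After a first wave, \eqref{eq:step} therefore gives \eqref{eq:ref} for the second. After a second wave, its error is far below the tolerance in Lemma \ref{lem:gen}(c). The reference path is chosen afresh in each generation, so these errors do not accumulate. The induction is complete.

\subsection*{The limit is smooth}

Freeze all the phases. The mean part of $X_l-X_{l-1}$ has norm at most $N_l^{-1}$ and does not involve $\theta_l$. Its oscillation has norm at most $1$ with weight $g$. So a derivative of order $q$ in $a$, with up to two derivatives in $t$, is at most
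\begin{equation}\label{eq:conv}
C(q!)^2\big(N_{l-1}^{5q}N_l^{-1}+N_l^{5q}\max_{\rm cubes}g(t)\big).
\end{equation}
The first term is summable in $l$ for every $q$.

For the second, note that a branch is no longer than the trunk before it. A wave at depth $j$ has therefore been amplified by trunk generation $j'=\lfloor j/2\rfloor$. Lemma \ref{lem:grow} gives $g(t)\le P_l\exp(-\sqrt{K_{j'}}/8)$ for $t\le t_{j'}$. As $l\to\infty$ one has $t_{j'}\to1$, and
\[
\sqrt{K_{j'}}\ge\exp(l^{3/2}/C)\gg\Lambda\,l!=\log N_l .
\]
So \eqref{eq:conv} is summable for every $q$, uniformly on compact subsets of $[0,1)$.

Hence $X_l$ converges to a limit $X\in C^2([0,1);C^\infty)$. The residuals tend to zero uniformly, so $\det\nabla X=1$ and $(\nabla X)^T\ddot X$ is a gradient. Each $X(t)$ is a local diffeomorphism of $\T^3$ of degree one, and is thus a diffeomorphism. Then $u=\dot X\circ X^{-1}$ solves the unforced Euler equations. It is smooth in space, including at $t=0$, and the equations make it smooth in time.

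\section{Rescaled vorticity moments of the new solutions}

\begin{proof}[Proof of Theorem \ref{th:main}]
Since $X$ preserves volume, the integrals can be taken over labels. Put
\[
\Sigma_p(t)=\sum_{0\le b\le|\log(1-t)|}e^{(p-\beta)b},
\]
the sum being over integers. This is comparable to the right side in the theorem.

\emph{Upper bound.} The errors in \eqref{eq:step} sum to less than $1$. The cubes that contain a given label are nested, so they belong to a single line of descent. If there are none, $|\nabla u|\le C$. Otherwise let $j$ be the last generation on that line with $t_j\le t$. By Lemma \ref{lem:gen}(b), the generations up to $j+1$ contribute at most $CA_jR_j^2$ to $|\nabla u|$. If there are later ones, then $t<t_{j+1}$ and they contribute at most $CA_j$. Each generation occupies a volume at most $2V$, so
\begin{equation}\label{eq:upper}
\int|\nabla u|^p\le C^p+C^p\sum_{A\le1/(1-t)}VA^pR^{2p},
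\end{equation}
where the sum runs over the generations of the tree.

On the trunk, $VA^pR^{2p}=A^{p-\beta}\,A^{-\beta/2}R^{2p}$. The factors $A^{-\beta/2}R^{2p}$ have a finite sum, because $\log A$ is cubic in the rank and $\log R$ is quadratic. So the trunk contributes at most a constant times $\Sigma_p(t)$.

A generation that is $q$ steps from the end of branch $b$ has rank at most $J+4+q$, and
\[
q^3/3\le b-\log A\le(J+4+q)^3 .
\]
For fixed $q$, at most $2(J+4+q)^3$ such generations have $\log A$ in a given unit interval. By \eqref{eq:V}, each has $V\le200^qe^{-\beta q^3/3}A^{-\beta}$. The branches thus contribute to \eqref{eq:upper} at most a constant times
\[
\Sigma_p(t)\sum_{q\ge0}(J+4+q)^3\,200^q\exp\big(2p(J+4+q)^2-\beta q^3/3\big).
\]
This series converges for every finite $p$.

\emph{Lower bound.} No further wave is placed on the good set at the end of branch $b$. On that set, (A) and \eqref{eq:step} give $|\omega|\ge e^b$ whenever $1-t\le e^{-b}$, since the model has vorticity $(K-1)e_3$. These sets are disjoint, and by \eqref{eq:vol} they have volumes at least $e^{-\beta b}/100$. So $\int|\omega|^p$ is at least a constant times $\Sigma_p(t)$ for $t$ near $1$.

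On the remaining compact interval the integral is continuous. It is also positive, since vorticity that vanishes identically at one time does so at all times. Finally, $|\omega|\le C|\nabla u|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:kerr}]
For $2m>\beta$, Theorem \ref{th:main} and \eqref{eq:Dm} give
\begin{equation}\label{eq:gam}
D_m^2\asymp\varpi_0^{-2\alpha_m}(1-t)^{-\gamma_m},\qquad\gamma_m=1+\frac{3-2\beta}{4m-3},
\end{equation}
with constants independent of $\varpi_0$. If $\beta=3/2$, every $\gamma_m$ equals $1$. Then $D_{m+1}/D_m\asymp\varpi_0^{\alpha_m-\alpha_{m+1}}$, so both sides of \eqref{eq:bound} are comparable to $1-t$. Since $\alpha_m>\alpha_{m+1}$, a small $\varpi_0$ makes this ratio less than $1$ for all $t\in[0,1)$ and all $m<m_*$.
\end{proof}

\section{Summary}

The scaling inferred in \cite{Kerr} occurs for an Euler flow with smooth data and no forcing. All the finite $D_m$ become singular at the same time and at the slowest rate that ordered moments allow. In particular the enstrophy is comparable to $(1-t)^{-1/2}$. The power of $T-t$ in the resulting bound cannot be improved, and Gibbon's question has a positive answer in the sense that some solutions track the bound up to constants.

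The ordering is not a general property of Euler singularities. By \eqref{eq:gam}, if $\beta<3/2$ then $D_{m+1}/D_m\to0$ for every $m$ and every $\varpi_0$. If $3/2<\beta<2$, all the $D_m$ blow up, but $D_{m+1}/D_m\to\infty$. Kerr's exponent is the boundary between these two behaviours.

Several questions remain. The data constructed here are not the anti-parallel tubes of \cite{Kerr}, and no stability is proved, so the fate of that particular flow is undecided. The constants depend on $m$, and no bound with a constant is claimed for $(1-t)D_\infty^2$. The estimates also do not show that $(1-t)D_m^2$ has a limit, or control the logarithmic derivatives from which the running singular times of \cite{Kerr} are computed.

\end{document}
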